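\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Universal hypergraphs for quantum isomorphism]{Universal hypergraphs for quantum isomorphism, zero-error capacity and private communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, up to finite dimensional quantum isomorphism, a single hypergraph with $O(n^2)$ vertices and edges contains every hypergraph with $n$ vertices and $n$ edges. Up to classical isomorphism, this requires exponential size. For graphs we obtain the same conclusion with $O(n^3)$ vertices. The proof gives an explicit strategy by which two entangled players, without communication or error, convert an arbitrary Boolean function of their $m$-bit inputs into an inner product of length $2m+2$.

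By transfer of strategies we obtain classical channels with zero-error capacity at most $\log(2d+2)$ and entanglement-assisted zero-error capacity exactly $d$. We further prove that, with shared entanglement, every Boolean function of two $m$-bit inputs has a perfectly private simultaneous message protocol with $4m+4$ classical bits, and that two servers can offer private retrieval from an $N$-bit database with $4\log N+1$ classical bits. Finally, we show that the number of answers in our strategy and the cost of private retrieval are optimal up to constant factors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An isomorphism game asks two separated players to convince a referee that two finite structures are the same. For graphs, the game is due to Atserias et al.\ \cite{AMRSVV}, who found non-isomorphic pairs on which entangled players never lose. Baziotis, Chatzinikolaou and Hoefer \cite{BCH}, building on \cite{HT}, introduced a synchronous isomorphism game for hypergraphs. One of their motivations is that the rules of a two-party task form a hypergraph, so that a quantum isomorphism can carry strategies from one task to another.

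In the commuting operator model, quantum isomorphism has several exact descriptions. It is equivalent to the non-triviality of the game algebra \cite{bigalois,BCH} and, for graphs, to the equality of homomorphism counts from planar graphs \cite{MR}. These results give no finite dimensional strategies. They also do not say how much simpler a task can become when it is moved along a quantum isomorphism.

In the present work we show that \emph{every} hypergraph can be moved into one fixed, small hypergraph, using finite dimensional entanglement. Let $n=2^m$. Our main results (Theorems \ref{t_hyp} and \ref{t_graph}) are the following.
\begin{itemize}
\item[(i)] There is a hypergraph $\Lambda_0$ with $2n^2$ vertices and $2n^2$ edges such that every hypergraph with at most $n$ vertices and $n$ edges is an induced subhypergraph of some $\Lambda\cong_{\rm q}\Lambda_0$.
\item[(ii)] There is a graph $G_0$ with $n^3$ vertices such that every graph with at most $n$ vertices is an induced subgraph of some $G\cong_{\rm q}G_0$.
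\end{itemize}
With classical isomorphism in place of $\cong_{\rm q}$, a counting argument forces size at least $2^{(n-1)/2}$ in both cases.

Behind (i) is a non-local game. Fix any function $f:\F^m\times\F^m\to\F$. Alice receives $x$ and Bob receives $y$. They answer with \emph{affine} functions $\alpha$ and $\beta$ on $\F^m$, and win if
\begin{equation}\label{e_rule}
\alpha(y)+\beta(x)=f(x,y).
\end{equation}
The function $f$ carries $n^2$ bits, whereas a deterministic strategy carries only $O(n\log n)$. For a typical $f$, classical players therefore do little better than guessing. We prove that finite dimensional entanglement wins with certainty for every $f$.

The construction has three consequences for classical communication assisted by entanglement.

\emph{Zero-error capacity.} Leung et al.\ \cite{LMMOR} showed that entanglement can raise the zero-error capacity of a classical channel from $\log 7$ to $\log 9$. Bri\"et, Buhrman and Gijswijt \cite{BBG} gave further examples, in which the bounds on the two capacities differ by a constant factor. We obtain an exponential gap, from at most $\log(2d+2)$ to exactly $d$ (Theorem \ref{t_capacity}).

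\emph{Private simultaneous messages.} In the model of Feige, Kilian and Naor \cite{FKN}, each player sends one message to a referee, who must learn $f(x,y)$ and nothing else. For arbitrary $f$, the best classical bound known to us is $O(2^{m/2})$ bits \cite{BIKK}. Shared entanglement was studied in this model in \cite{KN}. We show that it reduces the cost of every function to at most $4m+4$ classical bits (Theorem \ref{t_psm}).

\emph{Private information retrieval.} A user wishes to read one entry of an $N$-bit database held by two servers, without revealing its position to either \cite{CGKS}. The protocol of Dvir and Gopi \cite{DG} uses $2^{O(\sqrt{\log N\log\log N})}$ bits, and classical one-round protocols need $(5-o(1))\log N$ bits \cite{WdW}. If the servers are entangled with each other, we show that $4\log N+1$ bits suffice (Theorem \ref{t_pir}). The user and all messages are classical. The logarithmic protocol of \cite{KLLR}, by contrast, requires a quantum user who is entangled with the server.

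The closest earlier work concerns Hadamard matrices. Chan and Martin \cite{CM} and Gromada \cite{Gro} proved that Hadamard graphs of the same order are isomorphic in the commuting operator model. The hypergraphs in (i) have Hadamard graphs as incidence graphs, so the commuting operator version of (i) can be deduced from their theorem. Slofstra and Zhang \cite{SZ} obtained commuting operator strategies for broad classes of linear systems by small cancellation. The graph in (ii) lies inside an affine polar graph, whose quantum automorphism group was determined up to monoidal equivalence by Schmidt and Yamashita \cite{SY}. In finite dimensions, Schmidt \cite{Sch} found a quantum isomorphic pair of strongly regular graphs with different independence numbers. Our proofs do not use these results.

Two ingredients of the construction are borrowed. We pass from strategies to magic unitaries by the translation argument of \cite{AMRSVV}. Our measurements have the shape of the distributed Deutsch--Jozsa strategy \cite{BCT}, in which a diagonal matrix of signs is followed by a Fourier measurement. The new step is to replace the signs by operators, and to store the function in their commutation relations.

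Section \ref{s_prelim} fixes notation. In Section \ref{s_game} we construct the strategies, and in Section \ref{s_universal} the universal hypergraphs and graphs. There we also show that the graph and hypergraph isomorphism games need not be $*$-equivalent, a question raised in \cite{BCH}. Section \ref{s_transfer} contains the applications and Section \ref{s_optimal} the lower bounds.

\section{Notation and preliminaries}\label{s_prelim}

Logarithms written $\log$ are to base two. For $s,x\in\F^d$ we put $s\cdot x=\sum_i s_ix_i\in\F$. We write $\Aff_m$ for the additive group of affine functions $\F^m\to\F$; it has $2^{m+1}$ elements. A \emph{PVM} is a finite family of projections, some possibly zero, with sum $I$. It is \emph{real} if its members are real matrices.

\smallskip
\textbf{Non-local games.} Let $X,Y$ be finite question sets and $A,B$ finite answer sets. A correlation $p$ belongs to $\cl C_{\rm qc}$ if
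\[
p(a,b|x,y)=\langle P_{x,a}Q_{y,b}\xi,\xi\rangle
\]
for a unit vector $\xi$ and POVMs $(P_{x,a})_{a\in A}$, $(Q_{y,b})_{b\in B}$ such that each $P_{x,a}$ commutes with each $Q_{y,b}$. It belongs to $\cl C_{\rm q}$ if the two families can be taken to act on different factors of a finite dimensional tensor product. A strategy is \emph{perfect} if losing answers have probability zero. The \emph{classical value} of a game is the largest winning probability of a deterministic strategy on uniformly random questions.

If $P,Q$ are real projections on $\mathbb C^D$ and $\Omega=D^{-1/2}\sum_i e_i\otimes e_i$, then
\begin{equation}\label{e_trace}
\langle(P\otimes Q)\Omega,\Omega\rangle=D^{-1}\Tr(PQ).
\end{equation}
Thus, when two players measure real PVMs on $\Omega$, outcomes with orthogonal projections never occur together. For $D=2^k$, the state $\Omega$ consists of $k$ EPR pairs.

\smallskip
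\textbf{Quantum isomorphisms.} A hypergraph $\Lambda=(V,E)$ is specified by its $V\times E$ incidence matrix $A_\Lambda$. As in \cite{BCH}, repeated edges are allowed and every vertex lies in an edge. An \emph{induced subhypergraph} is given by a submatrix of $A_\Lambda$.

A \emph{magic unitary} is a matrix of projections whose rows and columns are PVMs. We write $\Lambda\cong_{\rm q}\Lambda'$ if the game $\mathrm{HypIso}(\Lambda,\Lambda')$ of \cite{BCH} has a perfect strategy in $\cl C_{\rm q}$. For simple graphs, $G\cong_{\rm q}G'$ refers to the game $\mathrm{Iso}(G,G')$ of \cite{AMRSVV}. The following criteria may be taken as definitions.

\begin{theorem}[{\cite[Lemma 3.3, Theorem 3.6]{BCH}, \cite{AMRSVV}}]\label{t_criterion}
\leavevmode
\begin{itemize}
\item[(i)] $\Lambda\cong_{\rm q}\Lambda'$ if and only if there are magic unitaries $(p_{v,v'})_{V\times V'}$ and $(p_{e,e'})_{E\times E'}$ on a non-zero finite dimensional Hilbert space such that $p_{v,v'}p_{e,e'}=0$ whenever $(A_\Lambda)_{v,e}\ne(A_{\Lambda'})_{v',e'}$.
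\item[(ii)] $G\cong_{\rm q}G'$ if and only if there is a magic unitary $(u_{v,v'})_{V\times V'}$ on such a space with $u_{v,v'}u_{w,w'}=0$ whenever exactly one of $vw$ and $v'w'$ is an edge.
\end{itemize}
\end{theorem}

\smallskip
\textbf{Zero-error capacity.} The \emph{confusability graph} $G$ of a classical channel joins two distinct inputs if they can produce the same output. Every graph arises in this way. The zero-error capacity, in bits per use, is
\[
C_0(G)=\sup_k \tfrac1k\log\alpha(G^{\boxtimes k}),
\]
where $\alpha(\cdot)$ is the independence number and $\boxtimes$ the strong product. We write $C_0^E(G)$ for the corresponding rate when sender and receiver share entanglement \cite{CLMW}. We use two known bounds.
\begin{itemize}
\item[(a)] If a $V\times V$ matrix $M$ over any field has non-zero diagonal entries and vanishes on pairs of distinct non-adjacent vertices, then $C_0(G)\le\log\operatorname{rank}M$ \cite{Hae}. Indeed, an independent set of $G^{\boxtimes k}$ indexes an invertible diagonal submatrix of $M^{\otimes k}$.
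\item[(b)] If $V$ is covered by $c$ cliques, then $C_0^E(G)\le\log c$. This follows from the bound $C_0^E(G)\le\log\vartheta(G)$ of \cite{Bei,DSW}, since the Lov\'asz number satisfies $\vartheta(G)\le c$.
\end{itemize}

\section{The affine game}\label{s_game}

\subsection{Game description}
From now on $m\ge1$ and $n=2^m$.

\begin{definition}
Let $f:\F^m\times\F^m\to\F$. The \emph{affine game} $\cl G_f$ has questions $x,y\in\F^m$ and answers $\alpha,\beta\in\Aff_m$. The players win if \eqref{e_rule} holds.
\end{definition}

Each player has $n$ questions and $2n$ answers.

\begin{example}
A function on $\F^2$ is affine precisely when its four values sum to zero. Hence, if $m=2$ and $\sum_{x,y}f(x,y)=1$, then $\cl G_f$ is a $4\times4$ version of the Mermin--Peres magic square game.
\end{example}

\begin{proposition}\label{p_classical}
Let $\delta>0$ and choose $f$ uniformly at random. The probability that $\cl G_f$ has classical value at least $\frac12+\delta$ is at most $(2n)^{2n}e^{-2\delta^2n^2}$. In particular, almost every $\cl G_f$ has classical value $\frac12+O(\sqrt{(\log n)/n})$.
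\end{proposition}

\begin{proof}
A fixed deterministic strategy wins on each of the $n^2$ question pairs independently with probability $\frac12$. Apply Hoeffding's inequality and sum over the $(2n)^{2n}$ deterministic strategies.
\end{proof}

\subsection{Construction of the strategy}
We first treat functions of the sum of the two questions. Let $W=\F^d$, and let $g:W\to\F$ be any function with $g(0)=0$.

\begin{lemma}\label{l_gamma}
There are real symmetric matrices $\gamma_a$, $a\in W$, on $K=(\mathbb C^2)^{\otimes W}$ such that
\[
\gamma_a^2=I,\qquad \gamma_a\gamma_b=(-1)^{g(a+b)}\gamma_b\gamma_a\qquad(a,b\in W).
\]
\end{lemma}

\begin{proof}
We use the Jordan--Wigner construction. Order $W$ linearly, let $\mathsf X_a,\mathsf Z_a$ be the real Pauli matrices on the tensor factor $a$, and put
\[
\gamma_a=\mathsf X_a\prod_{b<a}\mathsf Z_b^{\,g(a+b)}.
\]
This is a real symmetric involution. If $b<a$, the components of $\gamma_a$ and $\gamma_b$ commute on every factor other than $b$. On that factor they are $\mathsf Z^{g(a+b)}$ and $\mathsf X$, which gives the required sign. For $a=b$ the relation holds because $g(0)=0$.
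\end{proof}

\begin{theorem}\label{t_key}
There are real PVMs $(E_{x,s})_{s\in W}$, indexed by $x\in W$ and acting on $d+2^d$ qubits, such that
\begin{equation}\label{e_key}
E_{x,s}E_{y,t}\neq0\quad\Longrightarrow\quad(s+t)\cdot(x+y)=g(x+y).
\end{equation}
\end{theorem}

\begin{proof}
Let $H=\ell^2(W)\otimes K$. For $x,s\in W$, define $J_{x,s}:K\to H$ by
\[
J_{x,s}\,\xi=2^{-d/2}\sum_{r\in W}(-1)^{s\cdot r}\,e_r\otimes\gamma_{r+x}\,\xi .
\]
Then
\begin{equation}\label{e_gram}
J_{x,s}^*J_{y,t}=2^{-d}\sum_{r\in W}(-1)^{(s+t)\cdot r}\,\gamma_{r+x}\gamma_{r+y}.
\end{equation}
For $x=y$ the right-hand side is $\delta_{s,t}I$. Thus, for fixed $x$, the $2^d$ maps $J_{x,s}$ are isometries with orthogonal ranges. As $\dim H=2^d\dim K$, the projections $E_{x,s}:=J_{x,s}J_{x,s}^*$ form a real PVM.

For arbitrary $x,y$, substitute $r+x+y$ for $r$ in \eqref{e_gram}. This multiplies the character by $(-1)^{(s+t)\cdot(x+y)}$ and turns $\gamma_{r+x}\gamma_{r+y}$ into $\gamma_{r+y}\gamma_{r+x}$. The two indices add up to $x+y$ for every $r$, so Lemma \ref{l_gamma} gives
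\[
J_{x,s}^*J_{y,t}=(-1)^{(s+t)\cdot(x+y)+g(x+y)}\,J_{x,s}^*J_{y,t}.
\]
If the sign is $-1$, then $J_{x,s}^*J_{y,t}=0$ and hence $E_{x,s}E_{y,t}=0$.
\end{proof}

Operationally, a player with question $x$ applies $\gamma_{r+x}$ to $K$, controlled by the register $r$, and measures that register in the Fourier basis. The shared state does not depend on $g$.

\begin{theorem}\label{t_game}
For every $f:\F^m\times\F^m\to\F$ there are real PVMs $(P_{x,\alpha})_{\alpha\in\Aff_m}$ and $(Q_{y,\beta})_{\beta\in\Aff_m}$, indexed by $x,y\in\F^m$ and acting on $n^2+2m$ qubits, such that
\[
P_{x,\alpha}Q_{y,\beta}\ne0\quad\Longrightarrow\quad\alpha(y)+\beta(x)=f(x,y).
\]
In particular, $\cl G_f$ has a perfect strategy in $\cl C_{\rm q}$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{t_key} with $W=\F^m\times\F^m$ and $g=f+f(0,0)$. For $s,t\in W$, define affine functions
\[
\alpha_{x,s}(y)=s\cdot(x,y)+f(0,0),\qquad\beta_{y,t}(x)=t\cdot(x,y),
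\]
and set
\[
P_{x,\alpha}=\sum_{s:\,\alpha_{x,s}=\alpha}E_{(x,0),s},\qquad
Q_{y,\beta}=\sum_{t:\,\beta_{y,t}=\beta}E_{(0,y),t}.
\]
These are real PVMs. If $P_{x,\alpha}Q_{y,\beta}\ne0$, then $E_{(x,0),s}E_{(0,y),t}\ne0$ for some $s,t$ with $\alpha_{x,s}=\alpha$ and $\beta_{y,t}=\beta$. By \eqref{e_key},
\[
\alpha(y)+\beta(x)=(s+t)\cdot(x,y)+f(0,0)=g(x,y)+f(0,0)=f(x,y).
\]
The last assertion follows from \eqref{e_trace}.
\end{proof}

\section{Universal hypergraphs}\label{s_universal}

\subsection{The hypergraph isomorphism game}
For $f:\F^m\times\F^m\to\F$, let $\Lambda_f$ be the hypergraph whose vertices and edges are both indexed by $\F^m\times\Aff_m$, with
\[
(x,\alpha)\in(y,\beta)\quad\Longleftrightarrow\quad\alpha(y)+\beta(x)=f(x,y).
\]
It has $2n^2$ vertices and $2n^2$ edges, and each vertex lies in half of the edges. We write $\Lambda_0$ for the case $f=0$.

\begin{theorem}\label{t_hyp}
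The following hold.
\begin{itemize}
\item[(i)] $\Lambda_f\cong_{\rm q}\Lambda_0$ for every $f$.
\item[(ii)] Every hypergraph with at most $n$ vertices and at most $n$ edges is an induced subhypergraph of some $\Lambda_f$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) With the PVMs of Theorem \ref{t_game}, define matrices indexed by vertices and by edges, respectively:
\[
p^V_{(x,\alpha),(x',\alpha')}=\delta_{x,x'}P_{x,\alpha+\alpha'},\qquad
p^E_{(y,\beta),(y',\beta')}=\delta_{y,y'}Q_{y,\beta+\beta'}.
\]
Apart from zeros, each row and column lists the members of one PVM. Both matrices are therefore magic unitaries. If the product of the two displayed entries is non-zero, then $x=x'$, $y=y'$ and $(\alpha+\alpha')(y)+(\beta+\beta')(x)=f(x,y)$. We rewrite the last equality as
\[
\alpha(y)+\beta(x)+f(x,y)=\alpha'(y)+\beta'(x).
\]
It shows that $(x,\alpha)\in(y,\beta)$ in $\Lambda_f$ exactly when $(x',\alpha')\in(y',\beta')$ in $\Lambda_0$. Theorem \ref{t_criterion}(i) now applies.

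(ii) Identify the vertex set and the edge set of the given hypergraph with subsets of $\F^m$. Put $f(x,y)=0$ if the vertex $x$ lies in the edge $y$, and $f(x,y)=1$ in all other cases. The vertices $(x,0)$ and edges $(y,0)$ of $\Lambda_f$ give the required copy.
\end{proof}

\begin{remark}
A hypergraph with at most $M$ vertices and $M$ edges contains at most $M^{2n}$ ordered $n\times n$ submatrices. There are $(2^n-1)^n$ incidence matrices of that size, so a classically universal hypergraph has $M\ge\sqrt{2^n-1}$. The same count shows that the family $(\Lambda_f)_f$ contains at least $2^{n^2}/(2n^2)^{2n}$ isomorphism types.
\end{remark}

\begin{remark}
The matrix with entries $(-1)^{a\cdot y+b\cdot x+f(x,y)}$, with rows $(x,a)$ and columns $(y,b)$ in $\F^m\times\F^m$, is a Hadamard matrix of order $n^2$. Its Hadamard graph is the incidence graph of $\Lambda_f$. For this family, Theorem \ref{t_hyp} realises the quantum isomorphisms of \cite{CM,Gro} in finite dimensions.
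\end{remark}

\subsection{The graph isomorphism game}
Let $W=\F^d$ and $g:W\to\F$ with $g(0)=0$. Define $\Gamma_g$ to be the graph on $W\times W$ in which distinct vertices are adjacent according to the rule
\[
(x,s)\sim(y,t)\quad\Longleftrightarrow\quad(s+t)\cdot(x+y)=g(x+y).
\]
The graph $\Gamma_0$ is the affine polar graph $\mathrm{VO}^+(2d,2)$. For $S\subseteq W$, let $\Gamma_g[S]$ be the subgraph induced on $S\times W$.

\begin{theorem}\label{t_graph}
The following hold.
\begin{itemize}
\item[(i)] $\Gamma_g[S]\cong_{\rm q}\Gamma_0[S]$ for every $g$ and every non-empty $S\subseteq W$.
\item[(ii)] For $d=2m$ there is a set $S$ of size $n$ such that every graph with at most $n$ vertices is an induced subgraph of some $\Gamma_g[S]$. These graphs have $n^3$ vertices.
\end{itemize}
\end{theorem}

\begin{proof}
(i) The entries $u_{(x,s),(x',s')}=\delta_{x,x'}E_{x,s+s'}$, with $x,x'\in S$, form a magic unitary. If $u_{(x,s),(x,s')}u_{(y,t),(y,t')}\ne0$, then \eqref{e_key} gives
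\[
(s+t)\cdot(x+y)+g(x+y)=(s'+t')\cdot(x+y).
\]
Hence $(x,s),(y,t)$ are equal or adjacent in $\Gamma_g$ exactly when $(x,s'),(y,t')$ are equal or adjacent in $\Gamma_0$. By orthogonality along rows and columns, the vertices of the first pair are equal exactly when those of the second are. Theorem \ref{t_criterion}(ii) applies.

(ii) Following \cite{BS}, we use a Sidon set. Identify $W$ additively with $\mathbb F_{2^m}^2$, and let $S=\{(\lambda,\lambda^3):\lambda\in\mathbb F_{2^m}\}$. If $\lambda\ne\mu$ and $c=\lambda+\mu$, then
\[
\lambda^3+\mu^3=c^3+c\lambda\mu .
\]
So the sum of the two corresponding points of $S$ determines $\lambda+\mu$ and $\lambda\mu$, and therefore the set $\{\lambda,\mu\}$.

Now identify the vertices of the given graph with points of $S$. Put $g(x+y)=1$ for each pair of distinct non-adjacent vertices $x,y$, and let $g$ vanish elsewhere. Distinct pairs have distinct sums, so $g(x+y)=0$ for adjacent $x,y$. Thus $x\mapsto(x,0)$ is an induced embedding into $\Gamma_g[S]$.
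\end{proof}

Classically, a graph containing all $n$-vertex graphs as induced subgraphs has at least $2^{(n-1)/2}$ vertices \cite{Moo}.

Write $\Gamma_1$ for the graph $\Gamma_g$ with $g(z)=1$ for all $z\ne0$.

\begin{lemma}\label{l_rank}
We have $\alpha(\Gamma_1)=2^d$, while $\log\alpha(\Gamma_0)\le C_0(\Gamma_0)\le\log(2d+2)$.
\end{lemma}

\begin{proof}
The set $W\times\{0\}$ is independent in $\Gamma_1$, and the $2^d$ sets $\{x\}\times W$ are cliques in every $\Gamma_g$. This proves the first claim. For the second, consider the matrix over $\F$ with entries
\[
M_{(x,s),(y,t)}=1+(s+t)\cdot(x+y)=(1+s\cdot x)+t\cdot y+s\cdot y+x\cdot t .
\]
Its diagonal entries are $1$, and it vanishes on distinct non-adjacent pairs of $\Gamma_0$. The four summands on the right have ranks at most $1$, $1$, $d$ and $d$. Apply bound (a) of Section \ref{s_prelim}.
\end{proof}

Two synchronous games are \emph{$*$-equivalent} if there are unital $*$-homomorphisms between their game algebras in both directions.

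\begin{corollary}
Let $d\ge4$, and let $G$ and $G'$ be the complements of $\Gamma_1$ and $\Gamma_0$. Then $G\cong_{\rm q}G'$, but the game algebra of $\mathrm{HypIso}(G,G')$ is zero. In particular, $\mathrm{Iso}(G,G')$ and $\mathrm{HypIso}(G,G')$ are not $*$-equivalent.
\end{corollary}

\begin{proof}
The magic unitary of Theorem \ref{t_graph}(i) also works for the complements. By \cite[Proposition 3.9]{BCH}, the algebra of $\mathrm{HypIso}(G,G')$ is generated by a magic unitary $(u_{v,v'})$ with the following property. For $v\sim w$, the entries $u_{v,v'}$ and $u_{w,w'}$ commute, and their product vanishes unless $v'\sim w'$.

Let $C$ be a clique of size $2^d$ in $G$, and expand $1=\prod_{v\in C}\sum_{v'}u_{v,v'}$. A non-zero term would give a clique of size $2^d>2d+2$ in $G'$, contrary to Lemma \ref{l_rank}. Hence $1=0$.
\end{proof}

\section{Transfer of strategies}\label{s_transfer}

\subsection{Zero-error capacity}
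A channel with confusability graph $\Gamma_1$ transmits $d$ bits by the code $W\times\{0\}$. The quantum isomorphism $\Gamma_1\cong_{\rm q}\Gamma_0$ carries this code to $\Gamma_0$.

\begin{theorem}\label{t_capacity}
For every $d\ge1$, the graph $\Gamma_0=\mathrm{VO}^+(2d,2)$ on $4^d$ vertices satisfies
\[
C_0(\Gamma_0)\le\log(2d+2),\qquad C_0^E(\Gamma_0)=d .
\]
The entanglement-assisted capacity is attained with a single use of the channel.
\end{theorem}

\begin{proof}
The first inequality is Lemma \ref{l_rank}. Bound (b), applied to the cliques $\{x\}\times W$, gives $C_0^E(\Gamma_0)\le d$.

For the reverse inequality we use the coding scheme of \cite{CLMW}. Take the PVMs of Theorem \ref{t_key} with $g(z)=1$ for all $z\ne0$. If $(x,s)$ and $(y,t)$ are adjacent in $\Gamma_0$, then $E_{x,s}E_{y,t}=0$. For $x=y$ this is the orthogonality of a PVM, and for $x\ne y$ it follows from \eqref{e_key}.

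To send $x\in W$, Alice measures $(E_{x,s})_s$ on her half of $\Omega$ and feeds $(x,s)$ into the channel. Bob's half is then supported on the range of $E_{x,s}$. The inputs compatible with the channel output form a clique, so their projections are mutually orthogonal. Bob measures these projections and recovers $(x,s)$ with certainty.
\end{proof}

\begin{remark}
The map $(x,s)\mapsto((x,1),(s,s\cdot x))$ embeds $\Gamma_0$ as an induced subgraph of the symplectic graph $\mathrm{sp}(2d+2,\F)$. The graphs $\mathrm{sp}(2k,\F)$ have zero-error capacity $\log(2k+1)$, and $k=3$ is the example of \cite{LMMOR}. We obtain $C_0^E(\mathrm{sp}(2k,\F))\ge k-1$ for the whole family.
\end{remark}

\subsection{Private simultaneous messages}
Alice holds $x$, Bob holds $y$, and each sends one classical message to a referee, who has no access to their shared resources. The protocol is \emph{perfectly correct} if the referee always recovers $f(x,y)$. It is \emph{perfectly private} if the joint distribution of the messages depends only on the value $f(x,y)$.

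\begin{theorem}\label{t_psm}
Every $f:\F^m\times\F^m\to\F$ has a perfectly correct and perfectly private protocol in which the players share a finite dimensional state and send $2m+2$ bits each. The referee outputs the inner product of the two messages.
\end{theorem}

\begin{proof}
The players first run the strategy of Theorem \ref{t_game} and obtain $\alpha$ and $\beta$. Identify an affine function with its coefficient vector in $\F^{m+1}$, so that $\alpha(y)=\alpha\cdot(1,y)$. The vectors
\[
a=((1,x),\alpha),\qquad b=(\beta,(1,y))
\]
in $\F^{2m+2}$ are non-zero, and $a\cdot b=f(x,y)$.

The players also share an independent, uniformly random $T\in\mathrm{GL}_{2m+2}(\F)$, which can be included in their state. They send $Ta$ and $(T^\top)^{-1}b$. The inner product is unchanged, which proves correctness.

For $c\in\F$, let $\cl O_c$ be the set of pairs of non-zero vectors with inner product $c$. Given $(a,b)\in\cl O_c$, we can choose a basis whose first vector is $a$ and in which $b$ is the first coordinate functional (if $c=1$) or the second (if $c=0$). Hence the group acts transitively on $\cl O_c$. The pair of messages is therefore uniform on $\cl O_{f(x,y)}$, whatever the values of $x,y,\alpha,\beta$.
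\end{proof}

\subsection{Private information retrieval}
Two servers hold the same database $h:\F^d\to\F$, of size $N=2^d$. A user with a position $z$ sends one query to each server, receives one answer from each, and must output $h(z)$. The servers do not communicate. The protocol is \emph{perfectly private} if the distribution of each query is independent of $z$.

\begin{theorem}\label{t_pir}
Suppose that the servers share $N+\log N$ EPR pairs. Then there is a perfectly correct and perfectly private protocol with $4\log N+1$ bits of classical communication in total.
\end{theorem}

\begin{proof}
The user chooses $x\in\F^d$ uniformly, and sends $x$ to the first server and $y=x+z$ to the second. Each query is uniformly distributed. The servers measure $(E_{x,s})_s$ and $(E_{y,t})_t$ from Theorem \ref{t_key}, with $g=h+h(0)$. The first returns $s$ and $h(0)$, and the second returns $t$. By \eqref{e_trace} and \eqref{e_key},
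\[
h(z)=(s+t)\cdot z+h(0)
\]
with probability one.
\end{proof}

\begin{remark}
The servers may instead answer by Theorem \ref{t_psm}, applied to $f(x,y)=h(x+y)$. The total cost is then $6\log N+4$ bits, and the user learns only one entry of the database, whichever queries are sent. In all these protocols the saving is in communication. The entanglement consumed by one run is linear in the size of the table of the function.
\end{remark}

\section{Optimality}\label{s_optimal}

The left-hand side of \eqref{e_rule} does not depend on $f$. Thus a single decoding rule, with $2n$ answers per player, allows the players to realise any pattern of $n^2$ bits. We show that no decoding rule does so with $o(n)$ answers, even in the commuting operator model.

A \emph{test} on $(X,Y,A,B)$ is a functional of the form
\[
L(p)=\sum_{x,y}\pi(x,y)\sum_{a,b}D(x,y,a,b)\,p(a,b|x,y),
\]
where $\pi$ is a probability distribution and $D$ takes values in $[-1,1]$. We use Warren's theorem \cite{War}: if $N\ge k$, then $N$ real polynomials of degree at most $2$ in $k$ variables attain at most $(8eN/k)^k$ sign patterns in $\{\pm1\}^N$. Its use in communication lower bounds goes back to arguments of the kind in \cite{AFR}.

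\begin{theorem}\label{t_lower}
Let $L_1,\dots,L_N$ be tests on $(X,Y,A,B)$. Suppose that for each $\varepsilon\in\{\pm1\}^N$ there is $p\in\cl C_{\rm qc}$ with $L_i(p)=\varepsilon_i$ for all $i$. Then
\[
N\le320\,(|X||A|+|Y||B|).
\]
\end{theorem}

\begin{proof}
Let $\pi_i,D_i$ be the data of $L_i$. Introduce $k=16(|X||A|+|Y||B|)$ real variables $w^j_{x,a}$ and $\tilde w^j_{y,b}$, where $1\le j\le16$, and put
\[
q_i=\frac1{16}\sum_{j=1}^{16}\ \sum_{x,y,a,b}\pi_i(x,y)D_i(x,y,a,b)\,w^j_{x,a}\tilde w^j_{y,b}.
\]
These quadratic polynomials depend only on the tests. They are non-zero because the tests are. We claim that every $\varepsilon$ is within Hamming distance $N/8$ of a sign pattern of $(q_1,\dots,q_N)$.

Fix $\varepsilon$ and a realisation of a corresponding $p$. Set $u_{x,a}=P_{x,a}\xi$ and $v_{y,b}=Q_{y,b}\xi$. We regard their real span as a Euclidean space, using the real part of the inner product. Then $\langle u_{x,a},v_{y,b}\rangle=p(a,b|x,y)$.

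For real scalars $c_a$, Kadison's inequality gives $(\sum_ac_aP_{x,a})^2\le\sum_ac_a^2P_{x,a}$. Hence the Gram matrix of $(u_{x,a})_a$ is bounded above by the diagonal matrix of the marginals $p(a|x)$. The same holds for $(v_{y,b})_b$ and $p(b|y)$. Taking the tensor product of the two inequalities, we obtain
\[
\Big\|\sum_{a,b}D_i(x,y,a,b)\,u_{x,a}v_{y,b}^\top\Big\|_{\rm HS}^2\le\sum_{a,b}p(a|x)p(b|y)=1 .
\]
Let $T_i$ be the average of the matrices on the left with respect to $\pi_i$. Then $\|T_i\|_{\rm HS}\le1$ and $\Tr T_i=L_i(p)=\varepsilon_i$.

Take independent standard Gaussian vectors $\phi_1,\dots,\phi_{16}$, and substitute $w^j_{x,a}=\langle\phi_j,u_{x,a}\rangle$ and $\tilde w^j_{y,b}=\langle\phi_j,v_{y,b}\rangle$. The resulting random variable
\[
q_i=\frac1{16}\sum_j\phi_j^\top T_i\phi_j
\]
has mean $\varepsilon_i$ and variance at most $2\|T_i\|_{\rm HS}^2/16\le\frac18$. By Chebyshev's inequality, $\varepsilon_iq_i\le0$ with probability at most $\frac18$. So there is a point of $\mathbb R^k$ at which $\varepsilon_iq_i>0$ for at least $7N/8$ indices. After a small perturbation, no $q_i$ vanishes there. This proves the claim.

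The binary entropy of $\frac18$ is less than $0.55$, so a Hamming ball of radius $N/8$ has at most $2^{0.55N}$ points. Suppose that $\rho:=N/k\ge20$. The claim and Warren's theorem give $2^N\le2^{0.55N}(8e\rho)^k$, that is,
\[
0.45\,\rho\le\log(8e\rho).
\]
This fails at $\rho=20$, and beyond that point the left-hand side grows faster than the right. Therefore $N<20k$.
\end{proof}

\begin{corollary}
The following hold, even for strategies in $\cl C_{\rm qc}$.
\begin{itemize}
\item[(i)] Let $R:\F^m\times\F^m\times A\times B\to\F$. If the game with rule $R(x,y,a,b)=f(x,y)$ has a perfect strategy for every $f$, then $|A|+|B|\ge n/320$.
\item[(ii)] A perfectly correct one-round retrieval protocol for $N$-bit databases, with two entangled servers and classical messages of fixed lengths, communicates at least $\log N-10$ bits.
\end{itemize}
\end{corollary}

\begin{proof}
(i) Apply Theorem \ref{t_lower} to the $n^2$ tests in which $\pi$ is a point mass and $D=(-1)^R$.

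(ii) For each position $z$, let $\pi_z$ be the distribution of the queries. Let $D_z$ be the expected value of $(-1)^{\text{output}}$, given the queries and the answers. On the database $h$, the servers' correlation satisfies $L_z(p)=(-1)^{h(z)}$ for every $z$. If $c$ bits are communicated, then $|X||A|$ and $|Y||B|$ are at most $2^c$. Hence $N\le640\cdot2^c$.
\end{proof}

\begin{remark}
Part (i) shows that the number of answers in Theorem \ref{t_game} is optimal up to a constant factor. It does not show that the exponent $2$ in Theorem \ref{t_hyp} is optimal, since a quantum isomorphism need not preserve the coordinates $x$ and $y$. We leave open the best exponents in Theorems \ref{t_hyp} and \ref{t_graph}, and whether Theorem \ref{t_psm} has an analogue for three or more players.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AFR} N.~Alon, P.~Frankl and V.~R\"odl, \emph{Geometrical realization of set systems and probabilistic communication complexity}, Proc.\ FOCS 1985.

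\bibitem{AMRSVV} A.~Atserias, L.~Man\v{c}inska, D.~E.~Roberson, R.~\v{S}\'amal, S.~Severini and A.~Varvitsiotis, \emph{Quantum and non-signalling graph isomorphisms}, J.\ Combin.\ Theory Ser.\ B 136 (2019).

\bibitem{BS} L.~Babai and V.~T.~S\'os, \emph{Sidon sets in groups and induced subgraphs of Cayley graphs}, European J.\ Combin.\ 6 (1985).

\bibitem{BCH} G.~Baziotis, A.~Chatzinikolaou and G.~Hoefer, \emph{The hypergraph isomorphism game, Hopf algebras and Galois extensions}, arXiv preprint (2025).

\bibitem{Bei} S.~Beigi, \emph{Entanglement-assisted zero-error capacity is upper-bounded by the Lov\'asz $\vartheta$ function}, Phys.\ Rev.\ A 82 (2010).

\bibitem{BIKK} A.~Beimel, Y.~Ishai, R.~Kumaresan and E.~Kushilevitz, \emph{On the cryptographic complexity of the worst functions}, Proc.\ TCC 2014.

\bibitem{bigalois} M.~Brannan, A.~Chirvasitu, K.~Eifler, S.~Harris, V.~Paulsen, X.~Su and M.~Wasilewski, \emph{Bigalois extensions and the graph isomorphism game}, Comm.\ Math.\ Phys.\ 375 (2020).

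\bibitem{BCT} G.~Brassard, R.~Cleve and A.~Tapp, \emph{Cost of exactly simulating quantum entanglement with classical communication}, Phys.\ Rev.\ Lett.\ 83 (1999).

\bibitem{BBG} J.~Bri\"et, H.~Buhrman and D.~Gijswijt, \emph{Violating the Shannon capacity of metric graphs with entanglement}, Proc.\ Natl.\ Acad.\ Sci.\ USA 110 (2013).

\bibitem{CM} A.~Chan and W.~J.~Martin, \emph{Quantum isomorphism of graphs from association schemes}, J.\ Combin.\ Theory Ser.\ B 164 (2024).

\bibitem{CGKS} B.~Chor, O.~Goldreich, E.~Kushilevitz and M.~Sudan, \emph{Private information retrieval}, J.\ ACM 45 (1998).

\bibitem{CLMW} T.~S.~Cubitt, D.~Leung, W.~Matthews and A.~Winter, \emph{Improving zero-error classical communication with entanglement}, Phys.\ Rev.\ Lett.\ 104 (2010).

\bibitem{DSW} R.~Duan, S.~Severini and A.~Winter, \emph{Zero-error communication via quantum channels, noncommutative graphs, and a quantum Lov\'asz number}, IEEE Trans.\ Inform.\ Theory 59 (2013).

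\bibitem{DG} Z.~Dvir and S.~Gopi, \emph{2-server PIR with subpolynomial communication}, J.\ ACM 63 (2016).

\bibitem{FKN} U.~Feige, J.~Kilian and M.~Naor, \emph{A minimal model for secure computation}, Proc.\ STOC 1994.

\bibitem{Gro} D.~Gromada, \emph{Quantum symmetries of Hadamard matrices}, Trans.\ Amer.\ Math.\ Soc.\ 377 (2024).

\bibitem{Hae} W.~Haemers, \emph{On some problems of Lov\'asz concerning the Shannon capacity of a graph}, IEEE Trans.\ Inform.\ Theory 25 (1979).

\bibitem{HT} G.~Hoefer and I.~G.~Todorov, \emph{Quantum hypergraph homomorphisms and non-local games}, Dissertationes Math.\ 588 (2023).

\bibitem{KN} A.~Kawachi and H.~Nishimura, \emph{Communication complexity of private simultaneous quantum messages protocols}, Proc.\ ITC 2021.

\bibitem{KLLR} I.~Kerenidis, M.~Lauri\`ere, F.~Le Gall and M.~Rennela, \emph{Information cost of quantum communication protocols}, Quantum Inf.\ Comput.\ 16 (2016).

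\bibitem{LMMOR} D.~Leung, L.~Man\v{c}inska, W.~Matthews, M.~Ozols and A.~Roy, \emph{Entanglement can increase asymptotic rates of zero-error classical communication over classical channels}, Comm.\ Math.\ Phys.\ 311 (2012).

\bibitem{MR} L.~Man\v{c}inska and D.~E.~Roberson, \emph{Quantum isomorphism is equivalent to equality of homomorphism counts from planar graphs}, Proc.\ FOCS 2020.

\bibitem{Moo} J.~W.~Moon, \emph{On minimal $n$-universal graphs}, Proc.\ Glasgow Math.\ Assoc.\ 7 (1965).

\bibitem{Sch} S.~Schmidt, \emph{Quantum isomorphic strongly regular graphs from the $E_8$ root system}, Algebr.\ Comb.\ 7 (2024).

\bibitem{SY} S.~Schmidt and M.~Yamashita, \emph{Quantum symmetry of $3$-transitive graphs}, arXiv:2508.02562.

\bibitem{SZ} W.~Slofstra and L.~Zhang, \emph{Operator solutions of linear systems and small cancellation}, arXiv preprint (2024).

\bibitem{War} H.~E.~Warren, \emph{Lower bounds for approximation by nonlinear manifolds}, Trans.\ Amer.\ Math.\ Soc.\ 133 (1968).

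\bibitem{WdW} S.~Wehner and R.~de Wolf, \emph{Improved lower bounds for locally decodable codes and private information retrieval}, Proc.\ ICALP 2005.

\end{thebibliography}

\end{document}
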